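\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newtheorem{tm}{Theorem}[section]
\newtheorem{con}{Conjecture}
\newtheorem{prop}[tm]{Proposition}
\newtheorem{lm}[tm]{Lemma}
\newcommand{\bP}{\mathbb P}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bN}{\mathbb N}
\newcommand{\bC}{\mathbb C}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}

\title[Fat points of mixed multiplicities and powers of linear forms]
{Maximal rank for general fat points of mixed multiplicities, and the
Hilbert series of many powers of general linear forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 14C20, 13D40; Secondary: 13E10, 14H60}
\keywords{powers of linear forms, fat points, Hilbert series,
Weak Lefschetz property, inverse systems}

\begin{document}
\begin{abstract}
We show that a union of general fat points on a smooth polarized variety
of dimension $n$ has maximal rank in every degree once its length is at
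least $Csm^n$. Here $m$ is the largest multiplicity, $s$ is the number of
distinct multiplicities, and $C$ depends only on the polarized variety.
It follows that a quotient by powers of general linear forms with $s$
distinct exponents has Fr\"oberg's Hilbert series and the Weak Lefschetz
property whenever the smallest exponent occurs at least $cs$ times, where
$c$ depends only on the number of variables.
\end{abstract}
\maketitle

\section{Introduction}

Fix a field $\Bbbk$ of characteristic zero, positive integers
$d_1,\dots,d_r$ and general linear forms $\ell_1,\dots,\ell_r$ in $n+1$
variables, and put
$R=\Bbbk[x_0,\dots,x_n]/\langle\ell_1^{d_1},\dots,\ell_r^{d_r}\rangle$.
By Emsalem and Iarrobino \cite{EI}, $\dim R_j$ is the dimension of the
space of forms of degree $j$ with multiplicities at least $j-d_i+1$ at $r$
general points of $\bP^n$. One expects the Hilbert series of $R$ to be, in
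most cases, the series
\begin{equation}\label{eq:F}
\left[\frac{\prod_i(1-t^{d_i})}{(1-t)^{n+1}}\right]
\end{equation}
that Fr\"oberg \cite{F} conjectured for general forms. The brackets delete
the first non-positive term and all later ones.

The algebra $R$ has the Weak Lefschetz property (WLP) if multiplication by
a general linear form has maximal rank in each degree. Write $R_{n+1,r,d}$
for $R$ when all exponents equal $d$. Two conjectures have guided the study
of this case.

\begin{con}[\cite{I}]\label{con1}
The Hilbert series of $R_{n+1,r,d}$ is \eqref{eq:F}, unless
$r\in\{n+3,n+4\}$ or $(n+1,r)\in\{(3,7),(3,8),(4,9),(5,14)\}$.
\end{con}

\begin{con}[\cite{HSS}]\label{con2}
If $r\ge n+2\ge5$, then $R_{n+1,r,d}$ fails the WLP for $d\gg0$.
\end{con}

Boij and Lundqvist \cite{BL} classified the WLP for $r=n+2$. In \cite{BL2}
they showed that Conjecture~\ref{con1} fails when $r-n\ge3$ and $d\ge2$ are
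fixed and $n$ is large, and they gave counterexamples to
Conjecture~\ref{con2} in four and five variables. Conjecture~\ref{con1} is
known for $n=2$ and $r$ a square \cite{CM,E}.

On the geometric side, Alexander and Hirschowitz settled the case of double
points \cite{AH1}. They also proved \cite[Theorem 1.1]{AH2} that general fat
points of multiplicity at most $m$ have maximal rank in all degrees
$d\ge d_0(m)$. This does not reach Conjecture~\ref{con1} for a fixed $r$,
where degree and multiplicity grow proportionally. In that regime OpenAI
\cite{O1,O2} recently proved Nagata's conjecture and, for large $r$, its
analogue in every dimension; see also \cite{B,Ito}. These results give the
leading term of the Hilbert function as $m\to\infty$.

We determine the Hilbert function itself, in every dimension and for
unequal multiplicities.

\begin{tm}\label{thm:main}
Let $L$ be an ample line bundle on a smooth complex projective variety $X$
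of dimension $n\ge2$. There is a constant $C=C(X,L)$ with the following
property. Let $Z$ be a union of general fat points whose multiplicities are
at most $m$ and take $s$ distinct values. If
\[\max\{h^0(X,L^d),\ \deg Z\}\ge Csm^n,\]
then $H^0(X,L^d)\to H^0(Z,L^d|_Z)$ has maximal rank.
\end{tm}

Thus $d\ge C's^{1/n}m$ suffices. For bounded $s$ this is linear in $m$,
which is the best possible order. Nothing is assumed about the ratios of
the multiplicities or about how often each occurs. For points of comparable
multiplicity, a fixed positive proportion may all have different
multiplicities. Since $s\le m$, the theorem also gives
$d_0(m)=O(m^{1+1/n})$ in the theorem of Alexander and Hirschowitz.

\begin{tm}\label{thm:powers}
For each $n\ge2$ there is a constant $c$ with the following property. If
$d_1,\dots,d_r$ take $s$ distinct values and the smallest occurs at least
$cs$ times, then $R$ has Hilbert series \eqref{eq:F} and has the WLP. In
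particular, for every $r\ge c$, Conjecture~\ref{con1} holds for all $d$,
and Conjecture~\ref{con2} is false.
\end{tm}

We expect that the factor $s$ is unnecessary, but we do not prove this. The
constants are not computed.

The paper is arranged as follows. Section~\ref{sec:prel} collects the basic
degenerations. In Section~\ref{sec:simplices} we change the shape of a
lattice simplex up to a bounded error, and show how to remove a fat point
from it. Section~\ref{sec:curves} contains the main new tool, which
eliminates such errors exactly by running a sorting algorithm on a curve of
large genus. We apply it to equal multiplicities in
Section~\ref{sec:equal}, and prove both theorems in
Section~\ref{sec:proof}.

\section{Preliminaries}\label{sec:prel}

The generic ranks that we consider do not change under field extension, so
we work over $\bC$, and occasionally over $\bC((\tau))$. We fix $n\ge2$.
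Constants depend only on $n$ unless another dependence is indicated.

Put $\delta(m)=\binom{m+n-1}{n}$. A \emph{type} $Z$ is a finite list of
multiplicities $m_i$, and $|Z|=\sum\delta(m_i)$ is its length. We write
$Z+Z'$ for concatenation, and $m^{\times r}$ for $r$ copies of $m$. Let $V$
be a finite-dimensional space of rational sections of a line bundle on an
$n$-dimensional variety. Then $h(V;Z)$ denotes the dimension of the
subspace with multiplicities at least $m_i$ at general points. We say that
$Z$ \emph{kills} $V$ if $h(V;Z)=0$, and is \emph{independent on} $V$ if
$h(V;Z)=\dim V-|Z|$.

We write $V\leadsto V'$ if $\dim V=\dim V'$ and $h(V;Z)\le h(V';Z)$ for all
$Z$. By semicontinuity, this holds when $V'$ is the limit of $V$ on a
reduced component of the special fibre of a one-parameter family. Rescaling
coordinates gives two standard examples: the space of initial monomials at
a smooth point, and the associated graded space along a divisor. All these
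limits preserve inclusions.

Points of $\bZ^n$ are written $(x,\alpha)$ with
$\alpha=(\alpha_1,\dots,\alpha_{n-1})$, and $|\alpha|=\sum\alpha_i$. The
unit vectors of $\bZ^{n-1}$ are $\mathbf e_i$. We identify a finite set
$S\subset\bZ^n$ with the span of the monomials $z^xt^\alpha$. Affine
automorphisms of $\bZ^n$ do not change $h$. For
$f\colon\bN^{n-1}\to\bN$ of finite support, put
$[f]=\{(x,\alpha):0\le x<f(\alpha)\}$.

To \emph{compress} $S$ in a coordinate direction, take each line in that
direction and replace its $k$ points of $S$ by the points with coordinate
$0,\dots,k-1$. This operation is central in \cite{O2,Ito}.

\begin{lm}\label{lm:compress}
If $S'$ is a compression of $S$, then $S\leadsto S'$. Moreover, for each
$i$ and $k\ge1$ there is an inclusion-preserving operation
$S\leadsto[F]$ with the following property. If $S=[f]$, and $f$ decreases
strictly in $\alpha_i$ until it reaches zero, then
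\[F(\dots,j,\dots)=\sum_{u=0}^{k-1}f(\dots,kj+u,\dots),\]
where the displayed argument is the $i$th.
\end{lm}
\begin{proof}
Substitute $z=1+\tau z'$. The span of $k$ distinct powers of $z$ tends to
$\langle1,z',\dots,z'^{k-1}\rangle$, by the Vandermonde determinant. This
proves the first claim.

For the second, replace the coordinates $(x,\alpha_i)$ by
$(kx+\alpha_i,-x)$, and compress in the second and then in the first. If
$(x,\alpha)\in[f]$ and $\alpha_i\ge k$, then
$(x+1,\alpha-k\mathbf e_i)\in[f]$. So the lines with more than $j$ points
correspond to the points with $\lfloor\alpha_i/k\rfloor=j$.
\end{proof}

We call the second operation \emph{thinning by $k$} in direction $i$. An
\emph{initial segment} of $S$ is a subset on which some real linear form is
smaller than on the rest of $S$. Part (b) below is Dumnicki's cutting
method \cite{D}.

\begin{lm}\label{lm:cut}
\textup{(a)} Let $S_1\subset S_2$ be initial segments of $S$ for the same
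linear form. Suppose that $Z$ kills $S_1$ and is independent on $S_2$. Then
there is a set $S'$ with $S\setminus S_2\subset S'\subset S\setminus S_1$
and $|S'|=|S|-|Z|$, such that $h(S;Z+Z')\le h(S';Z')$ for all $Z'$.

\textup{(b)} Divide $S$ into sets $S_i$ by repeatedly splitting a set into
an initial segment and its complement. If each $Z_i$ kills $S_i$, then
$\sum Z_i$ kills $S$. The same holds for independence.
\end{lm}
\begin{proof}
Perturb the form so that it is rational and injective on $S$. Let $U$ be
the subspace vanishing on general points of type $Z$, and let $S'$ be the
set of largest monomials of elements of $U$. Then $U\leadsto S'$. No such
monomial lies in $S_1$. Every monomial outside $S_2$ occurs, since it can
be corrected by an element of the span of $S_2$. This proves (a), and the
same argument proves the first claim of (b). For independence, apply that
claim to subsets of the $S_i$ of size $|Z_i|$ that are killed by $Z_i$.
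\end{proof}

We next recall how to pass between monomials and curves. Let $q$ be a point
of a smooth projective curve $Y$. Let $z,t$ be functions that are regular
away from $q$ and have poles of orders $\gamma$ and $\gamma+1$ at $q$. Put
$A=\bC[z,t]$, and let $A_{\le e}$ be the subspace with pole order at most
$e$. The monomials $z^at^b$ with $b<\gamma$ have distinct pole orders and
form a basis of $A$. The relation $P(z,t)=0$ is monic of degree $\gamma$ in
$t$, and its monomials satisfy $\gamma a+(\gamma+1)b\le\gamma(\gamma+1)$.

\begin{lm}\label{lm:curve}
Let $\sigma\ge2$ and $H$ be real, and let $J\in\bN\cup\{\infty\}$. Filter
the space of polynomials
$\langle z^at^b:a+\sigma b<H,\ b<\gamma J\rangle$ by powers of $P$. The
$u$th graded piece is zero for $u\ge J$. For $u<J$ it lies between
$A_{\le e-\sigma\gamma^2}$ and $A_{\le e}$, where
$e=\gamma(H-\sigma\gamma u)$.
\end{lm}
\begin{proof}
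The monomials of $P$ satisfy $a+\sigma b\le\sigma\gamma$. So the space has
the basis $P^uz^at^b$ with $u<J$, $b<\gamma$ and $a+\sigma(\gamma u+b)<H$.
Now compare pole orders.
\end{proof}

The last lemma is a standard computation with limit linear series; compare
\cite{B}. Join two points $q',q''$ of a smooth curve $Y'$ by a chain
$E_1,\dots,E_{M-1}$ of rational curves. Let $\mathcal Y$ be a smoothing of
the resulting nodal curve over $\bC[[\tau]]$, with regular total space. We
say that $E_j$ has \emph{coordinate} $1-j/M$.

\begin{lm}\label{lm:node}
Let $\mathcal L$ be a line bundle on $\mathcal Y$ of degree $d_j$ on $E_j$.
Put $a'=\sum(1-j/M)d_j$ and $a''=\sum(j/M)d_j$. Then the limits on $Y'$ of
sections on the generic fibre are sections of
$\mathcal L|_{Y'}(\lfloor a'\rfloor q'+\lfloor a''\rfloor q'')$.
\end{lm}
\begin{proof}
Scale a section to have order $0$ along $Y'$. Let $o_j$ be its order along
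$E_j$, and put $o_0=o_M=0$. The horizontal part of its divisor is
effective, so $d_j\ge o_{j-1}-2o_j+o_{j+1}$. Summing with weights $1-j/M$
gives $a'\ge-o_1$, and $-o_1$ bounds the pole order at $q'$. The point
$q''$ is symmetric.
\end{proof}

\section{Degenerations of lattice simplices}\label{sec:simplices}

The \emph{eccentricity} of a real simplex $T\subset\mathbb R^n$ is its
diameter divided by its inradius. A set $S\subset\bZ^n$ is
\emph{$c$-close} to $T$ if it contains the lattice points of $T$ at
distance more than $c$ from the boundary, and lies in the simplex obtained
by moving each facet outwards by $c$. A \emph{$\Lambda$-set} is a set that
is $\Lambda$-close to a simplex of eccentricity at most $\Lambda$. We write
$\Delta(a_0,\dots,a_{n-1})$ for the simplex with vertices $0$, $(a_0,0)$
and $(0,a_i\mathbf e_i)$.

The first two lemmas are versions, with error terms, of the argument in
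\cite{O1,O2}. In particular, the use of a degenerating elliptic curve to
produce a real shear comes from \cite{O1}.

\begin{lm}\label{lm:reshape}
There is a constant $C$ with the following property. Let $S$ be a
$\Lambda$-set whose simplex $T$ has volume $v^n$. Let
$\Delta=\Delta(b_0,\dots,b_{n-1})$ have the same volume, with
$v/\Lambda'\le b_i\le v/\Lambda^C$ for $i\ge1$, and suppose that
$\varepsilon=\Lambda'^{\,C}/v<1$. Then $S\leadsto S'$, where
\[(1-\varepsilon)\Delta\cap\bZ^n\subset S'\subset(1+\varepsilon)\Delta.\]
\end{lm}
\begin{proof}
We use $O(1)$ operations, all of which preserve inclusions. It is therefore
enough to follow the lattice points of two homothetic copies of $T$, an
inner and an outer one. Each operation moves the boundary by at most
$\Lambda'^{\,O(1)}$ from its predicted position. For a compression this
holds because the number of lattice points on a segment is within $1$ of
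its length.

Suppose that exactly one of the facet inequalities of a simplex decreases
in a coordinate direction. Then every chord in that direction ends on this
facet. Sliding the chords onto the coordinate hyperplane produces a simplex
of the same volume with a facet in that hyperplane.

Now suppose that $j$ facets already lie in coordinate hyperplanes. Their
intersection is a simplex of dimension $n-j$. Its tangent cone at a vertex
has in its interior a primitive lattice vector of length $\Lambda^{O(1)}$.
Change the other $n-j$ coordinates, by a matrix with entries
$\Lambda^{O(1)}$, so that this vector is a coordinate direction, and
compress. After $n$ steps we reach a simplex $\Delta(a_0,\dots,a_{n-1})$ of
eccentricity $\Lambda^{O(1)}$. Permute the coordinates so that $a_0$ is
largest, and thin by $2$ in direction $1$. We may then assume that
$a_0\ge2a_i$ for $i\ge1$.

We claim that $(a_0,a_i)$ can be replaced by $(w,a_0a_i/w)$ for any real
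$w\ge2a_0$. Write $w=2\xi a_0+pa_i/2$ with $p\in\bN$ and $0\le\xi<1$. In
Lemma~\ref{lm:node} take $(Y',q',q'')=(\bP^1,0,\infty)$ and a very large
prime $M$. After a negligible change of $\xi$, we can choose a section $q$
through the component with coordinate $\xi$. Apply Lemma~\ref{lm:curve} to
the generic fibre, an elliptic curve, with $\gamma=2$ and in the variables
$z,t_i$. We obtain $\bigoplus V_\alpha t^\alpha$, where $V_\alpha$ is
$H^0(e(\alpha)q)$ up to the allowed error in $e$, and
\[e(\alpha)=2a_0\Bigl(1-\frac{2\alpha_i}{a_i}
-\sum_{l\ne i}\frac{\alpha_l}{a_l}\Bigr).\]
For an integer $0<e<M$, the limit of $H^0(eq)$ is
$\langle z^x:-\xi e\le x\le(1-\xi)e\rangle$. Indeed, Lemma~\ref{lm:node}
gives one inclusion, and both spaces have dimension $e$. After taking
limits and initial monomials, our simplex is therefore
\[\{\alpha\ge0,\ -\xi e(\alpha)\le x\le(1-\xi)e(\alpha)\}.\]
Replace $x$ by $x+p\alpha_i$. The slices parallel to the
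$(x,\alpha_i)$-plane are now homothetic to the triangle with vertices
$(0,0)$, $(2a_0,0)$, $(w,a_i/2)$. Compressing in $\alpha_i$ and then in $x$
proves the claim.

If $C$ is large, then $b_i\le a_i/2$, so the claim lets us replace each
$a_i$ by $b_i$ in turn. A last compression in every direction moves the
inner and the outer simplex to the origin.
\end{proof}

\begin{lm}\label{lm:crude}
There is a constant $C$ with the following property. Let $S$ be a
$\Lambda$-set with $n!\vol T=r\mu^n$, where $r\ge\Lambda^C$ is an integer
and $\mu\ge1$. If $\mu\le m-1$, then $m^{\times r}$ kills $S$. If
$\mu\ge m+n$, then $m^{\times r}$ is independent on $S$.
\end{lm}
\begin{proof}
Choose an integer $k$ such that $\kappa=r/k^n$ is $\Lambda^{O(1)}$, and is
large enough for Lemma~\ref{lm:reshape} to apply to
$\Delta(\kappa k\mu,k\mu,\dots,k\mu)$. If $C$ is large, then
$\varepsilon k\mu\le k-1$. Thin by $k$ in all directions. We get
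$S\leadsto[F]$ with
\[r(\mu-n-|\alpha|)\le F(\alpha)\le r\max(0,\mu+1-|\alpha|).\]
It remains to note that the set $\{0\le x<r(m-|\alpha|),\ \alpha\ge0\}$ has
$r\delta(m)$ elements and is killed by $r$ points of multiplicity $m$ on
the axis $t=0$.
\end{proof}

Call a type $Z$ a \emph{packet} if, for some $M\ge1$, it kills the
polynomials of degree less than $M$ and is independent on those of degree
at most $M$. A single fat point is a packet. The next lemma is what allows
us to mix multiplicities.

\begin{lm}\label{lm:remove}
For every $\Lambda$ there are $K$ and $\Lambda'$ with the following
property. If $S$ is a $\Lambda$-set and $Z$ is a packet with
$|S|\ge K|Z|$, then there is a $\Lambda'$-set $S'$ with $|S'|=|S|-|Z|$ and
$h(S;Z+Z')\le h(S';Z')$ for all $Z'$.
\end{lm}
\begin{proof}
For real numbers $0<\mu\le b_1,\dots,b_{n-1}$, define $w_{n-1}=\mu$ and
$w_{i-1}=w_i\mu/b_i$. Let $T(\mu,b)$ be the simplex with vertices $0$,
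$(w_0,0)$ and $(w_i,b_i\mathbf e_i)$. Compress it in the directions
$\alpha_1,\dots,\alpha_{n-1},x$, in this order. The $i$th step replaces the
vertices $(w_{i-1},0)$, $(w_i,b_i\mathbf e_i)$ by $(w_i,0)$,
$(w_{i-1},\mu\mathbf e_i)$, and the last step gives
$\Delta(\mu,\dots,\mu)$. In each step the longest chord has length $\mu$.
So the lattice points of any translate of $T(\mu,b)$ compress to a subset
of $\Delta(\mu,\dots,\mu)$ that contains all monomials of degree at most
$\mu-n$. Hence $Z$ kills the lattice points of any translate of
$T(M-\frac12,b)$, and is independent on those of any translate of
$T(M+n,b)$.

In the rest of the proof, constants may depend on $\Lambda$. Fix a large
integer $N$. Given a real number $a\gg NM$, the equations $a=Nb_i+w_i$, with
$\mu=M$, determine $b_{n-1},\dots,b_1$ successively and continuously. Since
$|Z|\ge\delta(M)$, for large $K$ we can choose $a$ so that
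$\Delta(a,b_1,\dots,b_{n-1})$ has the same volume as the simplex of $S$,
and then $b_i\gg M$. Apply Lemma~\ref{lm:reshape} and replace $x$ by
$a-N|\alpha|-x$. We may now assume that $S$ lies between the sets of
lattice points of the two simplices
\[\{\alpha\ge0,\ \theta\cdot\alpha\pm c\le x\le a-N|\alpha|\},
\qquad\theta_i=w_i/b_i,\quad c=O(1).\]
Put $\ell=x-\theta\cdot\alpha-w_0(1-\sum\alpha_i/b_i)$, so that
$T(M,b)=\{\alpha\ge0,\ \theta\cdot\alpha\le x,\ \ell\le0\}$.

The vertices of $T(M-\frac12,b)$ differ from those of $T(M,b)$ by $O(1)$ in
the $x$-coordinate only. So for a large constant $c'$, a translate of
$T(M-\frac12,b)$ contains $S_1=S\cap\{\ell\le-c'\}$.

Next put $b'=(1-c''/a)b$, and let $w'_i$ belong to $T(M+n,b')$. The numbers
$w'_0-w_0$ and $w'_i-\theta_ib'_i$ are non-negative and are $O(1+c''M/a)$.
On the other hand $a-Nb'_i-\theta_ib'_i=c''$. So if $c''$ and then $c'$ are
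large constants, the lattice points of $T(M+n,b')+(c,0)$ lie in
$S_2=S\cap\{\ell\le c'\}$.

Lemma~\ref{lm:cut}(a) now gives a set $S'$ that is $O(1)$-close to the
simplex with vertices $(w_0,0)$, $(a,0)$ and $(w_i,b_i\mathbf e_i)$.
\end{proof}

\begin{lm}\label{lm:bisect}
For every $\Lambda$ there are $U_0$ and $\Lambda'$ with the following
property. Let $S$ be a $\Lambda$-set with $|S|=\sum n_i$, where the $n_i$
are integers in $[U,2U]$ and $U\ge U_0$. Then $S$ can be divided, as in
Lemma~\ref{lm:cut}\textup{(b)}, into $\Lambda'$-sets of sizes $n_i$.
\end{lm}
\begin{proof}
Maubach \cite{M} gives a rule for repeatedly bisecting the simplex
$\{1\ge y_1\ge\dots\ge y_n\ge0\}$ at midpoints of edges, so that only
finitely many similarity classes occur. Identify the simplex of $S$ with
this one by an affine map. We cut the same edges, but not exactly at their
midpoints.

If there are at least two $n_i$, divide them into two non-empty groups
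whose sums differ as little as possible, hence by at most $2U$. Each sum is
then at least $|S|/6$. Consider the hyperplanes through a point of the
chosen edge and the $n-1$ vertices not on it. By continuity, one of them
divides $S$ according to the two sums, if points on the hyperplane are
assigned in lexicographic order. Both parts are $\Lambda$-close to their
simplices, and we repeat.

As long as the eccentricities are at most $\Lambda'$, comparing volumes
with lattice points shows that the edge is cut at the fraction
\[\tfrac12+O(U/|S|)+O_{\Lambda'}(|S|^{-1/n}).\]
The sizes $|S|$ decrease geometrically along each branch and stay at least
$U$. So for large $U_0$ the fractions lie in $[\frac17,\frac67]$, and the
errors along a branch have sum $O(1)$, independently of $\Lambda'$. An
error $\eta$ distorts the two pieces by affine maps of condition number
$1+O(\eta)$. The total distortion is thus $O(1)$, and a sufficiently large
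multiple $\Lambda'$ of $\Lambda$ works.
\end{proof}

\section{Balancing line bundles on a general curve}\label{sec:curves}

Let
$\Sigma=\{(\alpha_0,\dots,\alpha_{n-1})\in\bN^n:\sum\alpha_i=m\}$, with
$\alpha_1,\dots,\alpha_{n-1}$ as coordinates. Let $N,N_0,\dots,N_{n-1}$ be
line bundles on a curve $Y$. A rational section of $N\otimes\mathcal O(m)$
on $\bP(\bigoplus N_i)$ is a sum $\sum_{\alpha\in\Sigma}u_\alpha t^\alpha$,
where $u_\alpha$ is a rational section of
$N^{(\alpha)}=N\otimes\bigotimes N_i^{\alpha_i}$. It has multiplicity at
least $m$ at the $i$th coordinate point of the fibre over $p$ if and only if
\begin{equation}\label{eq:vertex}
\ord_pu_\alpha\ge\alpha_i\quad\text{for all }\alpha\in\Sigma.
\end{equation}
So placing a fat point there replaces $N_i$ by $N_i(-p)$. Note that
$\sum_{\alpha\in\Sigma}\alpha_i=\delta(m)$.

A \emph{position} $(g,\nu;e_1,\dots,e_k)$ consists of integers $g,\nu\ge0$
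and functions $e_j\colon\Sigma\to\bZ$ with $\sum_{j,\alpha}e_j(\alpha)=0$.
It is \emph{winning} if $m^{\times n\nu}$ kills
\[\bigoplus_{\alpha\in\Sigma}
H^0\Bigl(Y,N^{(\alpha)}\bigl(\textstyle\sum_je_j(\alpha)q_j\bigr)\Bigr)
\,t^\alpha\]
for some curve $Y$ of genus $g$, distinct points $q_j$, and line bundles
with $\deg N=g-1$ and $\deg N_i=\nu$. By semicontinuity the same then holds
for general data.

Constants may be moved between the $e_j$, since this only changes $N$. We
therefore keep track of each $e_j$ only up to a constant. A twist of $N$ by
a bundle of degree zero can be absorbed in the $N_i$ by taking an $m$th
root. The position $(g,\nu;0)$ is winning: using \eqref{eq:vertex} $\nu$
times for each $i$ leaves general line bundles of degree $g-1$.

An \emph{$(i,i')$-line} is a maximal subset of $\Sigma$ on which only
$\alpha_i$ and $\alpha_{i'}$ vary.

\begin{lm}\label{lm:moves}
A position is winning if one of the following moves takes it to a winning
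position.
\begin{itemize}
\item \emph{Merge:} replace two functions by their sum.
\item \emph{Split:} choose $\xi\in[0,1]$ and a real affine function
$\vartheta$. Replace one function $e$ by $e'=\lfloor\xi e+\vartheta\rfloor$
and $e''=e-e'$, and replace $g$ by $g-1$.
\item \emph{Sort:} choose $i\ne i'$ and integers $s_j\ge0$. Replace each
$e_j$ by $(e_j+s_j\alpha_i)^\uparrow-s_j\alpha_i$, where $\uparrow$
rearranges the values on each $(i,i')$-line to be non-decreasing in
$\alpha_i$. Replace $\nu$ by $\nu-2g-\sum s_j$.
\end{itemize}
\end{lm}
\begin{proof}
For merging, let two of the points $q_j$ come together.

For splitting, write $\vartheta=\sum_{i=0}^{n-1}\theta_i\alpha_i$. Increase
all $\theta_i$ slightly, and then perturb $\xi$ by much less. Without
changing $e'$, we may thus assume that $\xi$ and the $\theta_i$ are
rational and not integers, and that $\xi e+\vartheta$ takes no integer
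value. The integer part of $\theta_i$ only twists $N_i$ by a bundle of
degree zero, so we may also assume $0<\theta_i<1$.

Take winning data $Y',q',q'',\dots$ for the new position, and form
$\mathcal Y$ as in Lemma~\ref{lm:node}, with $M$ a common denominator. Let
the point carrying $e$ specialize to the component with coordinate $\xi$,
and the other marked points to their given places on $Y'$. Define $N$ by a
divisor specializing to $Y'$. Define $N_i$ by such a divisor of degree
$\nu-1$, plus a point specializing to the component with coordinate
$\theta_i$. Then $a'=\xi e+\vartheta$ and $a'+a''=e+m$, so
$\lfloor a'\rfloor=e'$ and $\lfloor a''\rfloor=e''+m-1$. Limits of sections
therefore belong to the system on $Y'$ with bundles $N|_{Y'}(-q'')$ and
$N_i|_{Y'}(q'')$. We can choose these to be the given winning bundles.

For sorting, put $c=2g+\sum s_j$. Use \eqref{eq:vertex} $c$ times to lower
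the degree of $N_{i'}$. A bundle of degree $2g$ has no base points, so
$N_i\otimes N_{i'}^{-1}$ now has a section $f$ of order exactly $s_j$ at
each $q_j$. Apply the automorphisms $t_{i'}\mapsto t_{i'}+\tau^{-1}ft_i$ of
the projective bundle. They change our vector bundle only at the $q_j$.

Near $q_j$, use $ft_i$ in place of $t_i$. The bundle is then determined by
the subspaces $\langle t^\alpha:e_j(\alpha)+s_j\alpha_i\ge l\rangle$, in
which the coefficients of the poles of order $l$ must lie. On each
$(i,i')$-line the automorphisms act as the exponential of a single Jordan
block. The limit of a subspace as $\tau\to0$ is invariant under this group,
so it is spanned by the monomials with the largest $\alpha_i$. The limit
bundle is therefore given by the sorted functions, and semicontinuity
applies. Finally use \eqref{eq:vertex} $c$ times for each index other than
$i'$.
\end{proof}

The set of moves is unchanged when all functions are negated; for sorting,
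exchange $i$ and $i'$. Sorting is monotone and commutes with adding
constants, so it does not increase distances in the maximum norm. Write
$\operatorname{osc}e=\max e-\min e$.

\begin{lm}\label{lm:halve}
There are constants $\eta>0$ and $C$ such that, if
$\operatorname{osc}e=G$ and $m\ge CG$, then $O(1)$ moves with all
$s_j\le1$ turn the single function $e$ into one of oscillation at most
$(1-\eta)G+C$.
\end{lm}
\begin{proof}
By symmetry we may assume that $0\le e\le G$, and that $e\le G/2$ on at
least half of $\Sigma$. Sort along the $(i,0)$-lines for $i=1,\dots,n-1$.
The set $\{e\le G/2\}$ becomes closed under decreasing
$\alpha_1,\dots,\alpha_{n-1}$. The points with one of these coordinates
below $k=\lfloor m/2n^2\rfloor$ make up a fraction at most
$(n-1)^2k/m<1/2$ of $\Sigma$. So this set contains $[0,k]^{n-1}$.

Suppose in general that $-c\le e\le G+c$, and that $e\le G+c-\eta G$ on
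$\Sigma\cap\prod[0,a_i)$, where $a_i>k$. We show how to replace one $a_i$
by $2a_i-G\ge\frac32a_i$, at the price of replacing $(c,\eta)$ by
$(c+1,\eta/2)$. After $O(1)$ repetitions the box contains $\Sigma$, which
proves the lemma.

Split $e$ into $e_1=\lfloor e/2\rfloor$ and $e_2=\lceil e/2\rceil$. Both
take values in $[-(c+1)/2,(G+c+1)/2]$, and this range is preserved by
sorting. Call a value \emph{low} if it is at least $\eta G/2$ below the
upper bound. Both functions are low on the box. Sort along the
$(0,i)$-lines with $s_1=0$ and $s_2=1$.

Consider a line that meets the box, with coordinate $x=\alpha_i$. The new
$e_1$ is low at its last $a_i$ points, or everywhere if the line is
shorter. The new $e_2$ is at most $\max_{x'\ge x}(e_2(x')-x'+x)$ at $x$, so
it is low for $x<a_i-G$. Merge the two functions and sort along the
$(i,0)$-lines.
\end{proof}

The heart of the next proof is a mesh sorting algorithm, adapted from those
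of Leighton \cite{L} and of Marberg and Gafni \cite{MG}. What matters is
that the number of rounds does not depend on $m$.

\begin{lm}\label{lm:exact}
Let $m\ge n$. If $|e|\le c$ and $\sum_\alpha e(\alpha)=0$, then $O_c(1)$
moves with all $s_j=O_c(1)$ turn $e$ into $0$.
\end{lm}
\begin{proof}
All functions below change by $O_c(1)$ between neighbouring points. So we
can sort one of them and fix the others, by taking their $s_j$ large
enough. By splitting we can create the zero function, and then the pair
$\pm\lfloor\vartheta\rfloor$ for any affine $\vartheta$. Call $\pm1_A$ a
\emph{signed set} of weight $\pm|A|$. We have two operations on signed
sets, which by symmetry we describe for $1_A$.

\emph{Cutting by a half-space $H$.} Create $\pm1_H$. Merge $1_H$ with
$1_A$, and split with $\xi=\frac12$ into $1_{A\cap H}$ and $1_{A\cup H}$.
Merge the latter with $-1_H$ to get $1_{A\setminus H}$.

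\emph{Pushing.} Let $\psi$ be a sum of at most two floors of affine
functions with bounded slopes, non-decreasing along the $(i,0)$-lines. Its
level sets divide these lines into segments. Create $\pm\psi$, sort
$1_A+\psi$, and merge with $-\psi$. This pushes $A$ to the upper end of
every segment. Sorting $1_A-\psi$ the other way pushes $A$ to the lower
ends.

Put $b=\lfloor\sqrt{m/n}\rfloor$, $a=b^2$ and
$Q_k=[0,a)^k\times\{0\}\subset\Sigma$. If a function has minimum $0$ and
maximum $c'>0$, then splitting with $\xi=1/c'$ separates the indicator of
its top level. So $e$ can be split into $O_c(1)$ signed sets of total
weight zero. Cut them along a grid of side $a$, and push each piece down
in all directions. We obtain $O_c(1)$ signed sets in $Q_{n-1}$. We will
pass from boundedly many signed sets in $Q_k$ to boundedly many in
$Q_{k-1}$. This suffices, since $Q_0$ is a point and the total weight
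remains zero.

First consider a subset of a square $[0,a)^2$ with coordinates $(x,y)$.
Group its rows into $b$ blocks of $b$ consecutive rows. To \emph{rotate the
rows}, push left, and then push right with
$\psi=\lfloor x/a\rfloor+\lfloor(x-by)/a\rfloor$. Row $y$ becomes a cyclic
interval ending just before $by \bmod a$. If the rows of a block have sizes
in $[u,u']$, then every column now meets that block in between
$\lfloor u/b\rfloor$ and $\lceil u'/b\rceil$ points. Proceed as follows.
\begin{enumerate}
\item Push down, so that the row sizes are monotone, and rotate the rows.
Summing over the blocks, we see that the column sizes differ by at most
$a/b+2b=3b$. Push down and then left. Now all but at most four blocks are
full or empty, and within each block the column sizes are monotone in $x$.
\item Push up with $\psi=\lfloor y/b\rfloor+\lfloor(y-x)/b\rfloor$. Within
each block, column $x$ becomes a cyclic interval ending just before
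$x\bmod b$. If $b$ consecutive columns have sizes in $[u,u']$ in a block,
they meet each of its rows in between $u$ and $u'$ points. By monotonicity,
the row sizes within a block differ by at most $b$.
\item Rotate the rows. Within each block the column sizes differ by at most
$2$. Push down. The column heights now differ by at most $8$.
\end{enumerate}

This procedure does not depend on the set, so it can be run in all parallel
planes at once. Given a signed set in $Q_k$, push it down in $\alpha_k$,
and run the procedure in the planes $(\alpha_i,\alpha_k)$ for
$i=1,\dots,k-1$. Each run replaces the height function by its average in
direction $i$, with an error of at most $8$. So the final heights differ by
$O(1)$. Cut the set into a slab $Q_{k-1}\times[0,u)$ and $O(1)$ layers, and
push each layer down into $Q_{k-1}$.

Two slabs of opposite signs merge to a signed set, which can be pushed down
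to a single slab. We may thus assume that all slabs have the same sign.
Since the total weight is zero, their total thickness is then $O_c(1)$, and
we cut them into layers as well.
\end{proof}

\begin{prop}\label{prop:win}
There is a constant $C$ with the following property. Let $G\ge2$,
$g\ge C\log G$ and $m\ge CG$. Suppose that $e\colon\Sigma\to\bZ$ has sum
zero and differs by at most $G$ from a linear form $\sum c_i\alpha_i$ with
real coefficients $|c_i|\le2$. Then $(g,3g^2;e)$ is winning.
\end{prop}
\begin{proof}
Let $\bar c$ be the mean of the $c_i$, and suppose that
$c_i<\bar c<c_{i'}$. Choose $\xi$ with $(1-\xi)c_i+\xi c_{i'}=\bar c$.
Split off $e_1=\lfloor\xi e\rfloor$, sort along the $(i,i')$-lines with
$s_1=0$ and $s_2=4$, and merge. Sorting exchanges two coefficients in the
linear form approximating $e_1$, and fixes the one approximating $e_2$. So
$c_i$ becomes $\bar c$, and the error grows by at most $2$. After at most
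$n-1$ such steps the linear form is constant, and
$\operatorname{osc}e=O(G)$.

Now apply Lemma~\ref{lm:halve} $O(\log G)$ times to make the oscillation
$O(1)$, and then apply Lemma~\ref{lm:exact}. For large $C$ we have used at
most $g$ moves, and each has lowered $\nu$ by at most $3g$.
\end{proof}

\section{Points of equal multiplicity on a lattice simplex}\label{sec:equal}

We first treat special numbers of points, by degenerating to a position as
in Proposition~\ref{prop:win}.

\begin{prop}\label{prop:special}
There is an integer $D=D(n)$ with the following property. Fix $\Lambda$,
let $\lambda$ be an integer that is large in terms of $\Lambda$, and put
$r=\lambda^D$. If $m$ is large in terms of $\lambda$, then $m^{\times r}$
kills every $\Lambda$-set $S$ with $|S|=r\delta(m)$.
\end{prop}
\begin{proof}
Put $g=\lfloor\sqrt\lambda\rfloor$, $\gamma=2g$ and $\beta=1-1/\lambda$.
Choose a multiple $k=\gamma k_1$ of $\gamma$ with
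$\lambda\le r/k^n\le2\lambda$, and put
\[b=k(m+1)-k_1/2,\qquad b^\pm=b\pm k_1/4,\qquad B=b/\beta.\]
The simplex $T$ of $S$ has $n!\vol T=r\mu^n$ with $|\mu-m|\le n$. Define
$\kappa$ by $\kappa B^n=r\mu^n$, so that $\lambda/2\le\kappa\le3\lambda$.
By Lemma~\ref{lm:reshape} we may assume that $S$ lies between the sets of
lattice points of
\[\Delta^\pm=\Delta(\kappa B^\pm,B^\pm,\dots,B^\pm),\qquad
B^\pm=B\pm\lambda^C.\]
Here $C$ does not depend on $D$. We take $D\ge n$ so large that
$k\ge\lambda^{C+3}$. At every stage below, the dimension of our space will
be $\delta(m)$ times the number of unused points.

\emph{Step 1: cutting off a ridge.} Let
$R^\pm=\Delta^\pm\cap\{|\alpha|\ge b^\pm\}$ and
$\epsilon=1-b^\pm/B^\pm$. The barycentric coordinates of $\Delta^\pm$ are
$\xi_i=\alpha_i/B^\pm$ and two more, $\xi'$ and $\xi''$. Put
$\sigma_j=(\xi_1+\dots+\xi_j)/(1-\epsilon)$. Then $R^\pm$ is given by
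$(\xi'+\xi'')/\epsilon\le\sigma_{n-1}$.

The hyperplanes $\xi'/\epsilon=\sigma_j$ and
$(\xi'+\xi'')/\epsilon=\sigma_j$ cut $R^\pm$ into simplices, one for each
interlacing of $\xi'/\epsilon\le(\xi'+\xi'')/\epsilon$ with the $\sigma_j$.
If $j\le n-2$ of the $\sigma$'s lie below $(\xi'+\xi'')/\epsilon$, the
simplex has volume $\epsilon^2(1-\epsilon)^j\vol\Delta^\pm$. To see this,
write a uniform point of $\Delta^\pm$ as a normalized vector of independent
exponential variables. The two sequences are then, up to a common factor,
the arrival times of independent Poisson processes with rates $\epsilon$
and $1-\epsilon$.

Assign $r_j=r\lambda^{-2}\beta^j$ points to such a simplex. This is an
integer, since $D\ge n$. As $\lambda$ and $m$ grow,
\[\epsilon=\lambda^{-1}\Bigl(1\mp(1+o(1))\frac{\lambda}{4\gamma m}\Bigr).\]
So the simplex has volume $r_j\mu_j^n/n!$, where
$\mu_j=m\mp(1+o(1))\lambda/(2n\gamma)+O(1)$. Its eccentricity is
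$\lambda^{O(1)}$, with an exponent independent of $D$. We now fix $D$ so
large that Lemma~\ref{lm:crude} applies to all these simplices. Since
$\lambda/\gamma$ is large, Lemma~\ref{lm:cut}(b) shows that the assigned
points kill $S\cap\{|\alpha|>b^+\}$ and are independent on
$S\cap\{|\alpha|>b^-\}$. By Lemma~\ref{lm:cut}(a), we may use them to
replace $S$ by a set lying between the sets of lattice points of
$\Delta^\pm\cap\{|\alpha|\le b^\pm\}$.

From now on, $\approx$, $\lesssim$ and $\gtrsim$ allow additive errors of
size $\lambda^{O(1)}$, independent of $m$.

\emph{Step 2: making the height linear.} Thin by $k_1$ in direction $1$ and
by $k$ in the other directions. Comparing with the two bounding sets, we
get $[F]$, where $F$ has support exactly
\[\{j\in\bN^{n-1}:j_1+\gamma(j_2+\dots+j_{n-1})<\gamma(m+1)\}.\]
Put $\gamma_1=\gamma$, and $\gamma_i=1$ for $i>1$. Let $y_i=j_i/\gamma_i$
and $y_0=m-\sum_{i\ge1}y_i$. On the support we have
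\begin{equation}\label{eq:height}
F\lesssim\phi,\qquad F\gtrsim\min(\phi,km/3),\qquad
F\gtrsim\phi\ \text{ where }y_0\ge n.
\end{equation}
Here $\phi=\sum_{i\ge0}w_iy_i$, with $w_0=\kappa k^n/(\gamma\beta)$ and
$w_i=w_0/\lambda$ for $i\ge1$. Indeed, when $y_0\ge n$, all terms of the
sums in Lemma~\ref{lm:compress} are present. The first term is always
present, and it is at least $\kappa(B^--b)\ge km/3$.

For $i=1,\dots,n-1$ in turn, put
$p=\lfloor(w_0-\lambda^2)/\gamma_i\rfloor$, replace $x$ by $x+pj_i$, and
compress in $j_i$ and then in $x$. We claim that \eqref{eq:height}
persists, with $(w_0,w_i)$ replaced by $(w_i+p\gamma_i,\ w_0-p\gamma_i)$.
Note that $w_0$ does not decrease, and that all coefficients stay at least
$\lambda^2$.

Consider a line with coordinate $u=j_i\in[0,l]$. Its rows become
$[pu,\,pu+F(u))$. Since $m$ is large, \eqref{eq:height} gives
$pu+F(u)\ge pl$. Hence the new height at $u$ is the $(u+1)$st largest of
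the right endpoints, minus $pu$. The function $\psi(u)=\phi(u)+pu$ is
non-decreasing. All right endpoints are $\lesssim\psi(u)$, and those with
$y_0\ge n$ are $\approx\psi(u)$. The remaining $O(\gamma)$ endpoints come
last, and they are $\gtrsim\min(\psi(0),km/3+pl)$. So the $(u+1)$st largest
is always $\lesssim\psi(l-u)$ and $\gtrsim\min(\psi(0),km/3+pl)$, and it is
$\approx\psi(l-u)$ when $y_0\ge n$. This proves the claim.

At the end, $\lambda^2\le w_i<\lambda^2+\gamma$ for $i\ge1$. So
$\phi\le km/3$ where $y_0<n$, and therefore $F\approx\phi$ on the whole
support.

\emph{Step 3: passing to a curve.} Let $(Y,q)$ be a general pointed curve
of genus $g$. Choose functions whose only poles are at $q$, of orders
$\gamma=2g$ and $\gamma+1$. Apply Lemma~\ref{lm:curve} in the variables
$z,t_1$, with $\sigma=(w_0-w_1)/\gamma$. This gives
$[F]\leadsto\bigoplus_{\alpha\in\Sigma}V_\alpha t^\alpha$, where
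\[A_{\le E(\alpha)-G}\subset V_\alpha\subset A_{\le E(\alpha)+G},\qquad
E(\alpha)=\sum\gamma w_i\alpha_i,\quad G=\lambda^{O(1)}.\]

We next make the $V_\alpha$ complete linear series. Impose
\eqref{eq:vertex} over a general point, and let that point tend to a given
$p\in Y$. In characteristic zero this replaces each $V_\alpha$ by the
member of codimension $\alpha_i$ of its vanishing filtration at $p$; this
is the continuity of osculating flags. Doing so for every $i$ uses $n$
points and gives the member of codimension $m$.

Do this first at $q$. Since $m>2G$, the result is $A_{\le E'(\alpha)}$ with
$E'\approx E-m$. The ring $A$ is the coordinate ring of a plane curve and
has codimension at most $\binom\gamma2$ in its normalization. So its
conductor has degree at most $\gamma^2$. Repeat the operation at the points
$p_1,\dots,p_\rho$ of the conductor. This imposes conditions
$\ord_{p_j}\ge n_j$ with $m\le n_j\le m+\gamma^2$.

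The $n_j$ do not depend on $\alpha$. Indeed, $E'(\alpha)\ge\lambda^2m$, so
by Riemann--Roch $A_{\le E'(\alpha)}$ and $A$ have the same image in the
sum of the spaces of $(m+2\gamma^2)$-jets at the $p_j$. The divisor
$\sum n_jp_j$ contains the conductor. Thus our spaces are now
$H^0(L_\alpha)$, for the non-special line bundles
$L_\alpha=\mathcal O(E'(\alpha)q-\sum n_jp_j)$.

\emph{Step 4: conclusion.} We have $\chi(L_\alpha)\approx\sum v_i\alpha_i$,
where $v_i=\gamma w_i-\rho-1\ge\lambda^2$. Let $r'$ be the number of unused
points. Summing over $\Sigma$ shows that $|r'-\sum v_i|\le1$ for large $m$.
Choose integers $\nu_i$ with sum $r'$ and $|\nu_i-v_i|\le2$, and put
\[e(\alpha)=\chi(L_\alpha)-\sum\nu_i\alpha_i.\]
This function has sum zero. It satisfies the hypotheses of
Proposition~\ref{prop:win}, because its error is $\lambda^{O(1)}$ and
$g\gg\log\lambda$.

For each $i$, impose \eqref{eq:vertex} over $\nu_i-3g^2\ge g$ general
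points of $Y$. By Jacobi inversion, we obtain the system of the position
$(g,3g^2;e)$ with general bundles $N_i$. Only finitely many functions $e$
can occur, so $(Y,q)$ may be chosen general for all of them at the start.
The remaining points then kill the system.
\end{proof}

\begin{tm}\label{thm:equal}
For every $\Lambda$ there is an $r_0$ such that, for all $r\ge r_0$ and all
$m\ge1$, the type $m^{\times r}$ kills every $\Lambda$-set with
$r\delta(m)$ elements.
\end{tm}
\begin{proof}
Take $\Lambda'$ from Lemma~\ref{lm:bisect}, and take $\lambda$ large in
terms of $\Lambda'$. Every large $r$ is a sum of copies of the coprime
numbers $\lambda^D$ and $(\lambda+1)^D\le2\lambda^D$. So
Lemma~\ref{lm:bisect}, Proposition~\ref{prop:special} and
Lemma~\ref{lm:cut}(b) prove the theorem for $m\ge m_0(\Lambda)$.

It remains to find a threshold for each fixed $m$. Let $\rho\ge0$. If $S$
is large, its points within distance $O_\Lambda(m)$ of a chosen facet
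contain $\rho$ translates of the set of monomials of degree less than $m$,
separated by parallel hyperplanes. So $m^{\times\rho}$ is independent on
this initial segment. By Lemma~\ref{lm:cut}(a) with $S_1=\emptyset$, we can
use $\rho$ points to replace $S$ by a $\Lambda''$-set, where $\Lambda''$
does not depend on $\rho$.

Choose a large $M\ge m_0(\Lambda'')$ such that $u=\delta(M)/\delta(m)$ is
an integer. By the theorem of Alexander and Hirschowitz \cite{AH2} quoted
in the introduction, $m^{\times u}$ kills the polynomials of degree less
than $M$. Shrinking such a configuration to the origin therefore gives an
$M$-fold point as its flat limit. Write $r=\rho+ur'$ with $0\le\rho<u$.
For large $r'$, the type $M^{\times r'}$ kills the $\Lambda''$-set, and
hence so does $m^{\times ur'}$.
\end{proof}

\section{Mixed multiplicities and the proofs of the main theorems}
\label{sec:proof}

Apply Theorem~\ref{thm:equal} to sets lying between the monomials of degree
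less than $M$ and those of degree at most $M$. It shows that
$m^{\times r}$ is a packet for all $m$, once $r$ exceeds a bound depending
only on $n$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We first reduce to a lattice simplex. Choose $p$ such that $L^p$ is very
ample. Let $n-1$ general divisors in $|L^p|$ meet in the smooth curve $Y$,
and put $a=\deg L|_Y$. At a point of $Y$, use their local equations $t_i$
and a parameter $z$ on $Y$ as coordinates. Let $S$ be the set of
lexicographically initial exponents of $H^0(L^d)$, comparing $\alpha$
first. Then $H^0(L^d)\leadsto S$.

Dividing by the $t_i$ and restricting, one at a time, shows that
$x\le a(d-p|\alpha|)$ on $S$. Conversely, for large $j$ the map
$H^0(X,L^j)\to H^0(Y,L^j)$ is onto, and all vanishing orders up to
$aj-2g(Y)$ occur. So, for $T=\Delta(a,1/p,\dots,1/p)$ and a constant $c$,
\[(d-c)T\cap\bZ^n\subset S\subset dT,\]
where the left side is omitted if $d<c$.

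If $|S|>|Z|$, add simple points to $Z$ until equality holds; this increases
$s$ by at most one. If $|S|<|Z|$, add lattice points to $S$ in the order in
which they enter the dilates of $T$. In either case $S$ is a $\Lambda$-set
with $\Lambda=\Lambda(X,L)$. It suffices to prove that $Z$ kills $S$ when
$|S|=|Z|\ge Csm^n$.

Let $U_0,\Lambda_1$ be given by Lemma~\ref{lm:bisect} for $\Lambda$. Let
$K\ge2$ and $\Lambda_2\ge\Lambda_1$ be given by Lemma~\ref{lm:remove} for
$\Lambda_1$. Let $r_0$ be given by Theorem~\ref{thm:equal} for $\Lambda_2$,
and increase it so that $r_0$ or more points of equal multiplicity always
form a packet. Put $U=\max(U_0,K,r_0)\,\delta(m)$.

Divide the points of each multiplicity into \emph{blocks} with length in
$[U,U+\delta(m))$ and a remainder of length less than $U$. Each block has
at least $r_0$ points. If a remainder has at least $2Kr_0$ points, divide
it into $2K$ nearly equal parts. Otherwise divide it into single points.
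Altogether this gives at most $2Kr_0s$ packets, each of length at most
$U/K$. The number of blocks is at least $(|Z|-sU)/2U$, which exceeds
$2Kr_0s$ if $C$ is large. Attach each packet to a different block.

We have now written $Z=\sum Z_i$ with $U\le|Z_i|\le2U$, where each $Z_i$
consists of a block and at most one packet. By Lemma~\ref{lm:bisect},
divide $S$ into $\Lambda_1$-sets $S_i$ of sizes $|Z_i|$.
Lemma~\ref{lm:remove} uses the packet, if there is one, to replace $S_i$ by
a $\Lambda_2$-set whose size is the length of the block. By
Theorem~\ref{thm:equal} the block kills this set. Thus $Z_i$ kills $S_i$,
and $Z$ kills $S$ by Lemma~\ref{lm:cut}(b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:powers}]
Let $d$ be the smallest exponent, and let $j\ge d$. By \cite{EI}, $R_j$
corresponds to the multiplicities $j-d_i+1$ for $d_i\le j$. The largest is
$m=j-d+1$, and it occurs at least $cs$ times. So the length is at least
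$csm^n/n!$. For large $c$, Theorem~\ref{thm:main} gives
\[\dim R_j=\max\Bigl(0,\ \binom{j+n}{n}
-\sum_{d_i\le j}\binom{j-d_i+n}{n}\Bigr).\]
For $j<2d$, the difference on the right is the coefficient of $t^j$ in
$\prod(1-t^{d_i})/(1-t)^{n+1}$. If $c\ge2^n$, it is non-positive for
$j=2d-1$, because $\delta(2d)\le2^n\delta(d)$. Hence $R$ has the Hilbert
series \eqref{eq:F}.

For a general linear form $\ell$, the quotient $R/\langle\ell\rangle$ is an
algebra of the same kind in $n$ variables. After increasing $c$, its
Hilbert series is $[\prod(1-t^{d_i})/(1-t)^n]$; for $n=2$ this is Hermite
interpolation on $\bP^1$. By \cite[Lemma 4]{F}, this series is the
truncation of $1-t$ times \eqref{eq:F}. So multiplication by $\ell$ on $R$
has maximal rank in every degree.
\end{proof}

\end{document}
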